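\documentclass[10pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{MThm}{Main Theorem}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\cA{\mathcal{A}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}
\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}\def\cP{\mathcal{P}}
\def\ox{\otimes}\def\l{\lambda}\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Positive representations of the modular double\\ and fusion for the Virasoro algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every central charge $c>28$ the direct integrals of unitary Virasoro modules of lowest weight at least $(c-1)/24$ are closed under the fusion of the Virasoro conformal net. The resulting braided tensor category is equivalent to the category of positive representations of the modular double of $\mathcal U_q(\mathfrak{sl}(2,\R))$. This is the split real analogue of the Kazhdan--Lusztig equivalence proposed by Ponsot--Teschner and Frenkel--Ip. We construct the screening charges of a free field as positive self-adjoint operators, show that their commutant is the Virasoro algebra, and build the equivalence from quantum dilogarithms of these charges.
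\end{abstract}

\tableofcontents

\section{Introduction}

Kazhdan and Lusztig \cite{KL} showed that finite-dimensional representations of a quantum group and highest weight representations of an affine Lie algebra form equivalent braided tensor categories. A variant of this correspondence uses a $W$-algebra, realized in a free field as the commutant of screening operators that satisfy quantum group relations \cite{FF,St}. For $\mathfrak{sl}(2)$ the $W$-algebra is the Virasoro algebra, and finite-dimensional representations correspond to its degenerate modules.

The split real quantum group has a continuous category instead. Put
\begin{equation}
q=e^{\pi ib^2},\qquad Q=b+b^{-1},\qquad c=1+6Q^2 .
\end{equation}
Faddeev's modular double \cite{Fa} of $\mathcal U_q(\mathfrak{sl}(2,\R))$ has representations $P_\l$, $\l\geq0$, by positive self-adjoint operators. Their direct integrals form a braided tensor category $\cP_b$ \cite{PT2,BT}. Ponsot and Teschner \cite{PT1} proposed that $\cP_b$ governs the fusion of the irreducible unitary Virasoro modules
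\begin{equation}
V_\l\quad\text{of central charge $c$ and lowest weight }\ Q^2/4+\l^2 .
\end{equation}
Frenkel and Ip constructed positive representations in higher rank. They named an equivalence with representations of $W$-algebras as one of three main directions for the theory, the Virasoro algebra being the first case \cite[Section 5]{FI}.

Such an equivalence requires a tensor product of Virasoro modules that allows direct integrals. The vertex algebra tensor product of \cite{CJORY} is defined for $C_1$-cofinite modules, and these do not include the $V_\l$. The theory of conformal nets does provide one: all representations of the Virasoro net form a braided tensor category under the Doplicher--Haag--Roberts product $\boxtimes$, equivalently under Connes fusion \cite{FRS,Gui}. This category is known for $c<1$ \cite{KaL}, and fusion rules have been computed at $c=1$ \cite{RT}. In our range the $V_\l$ are known to have infinite statistical dimension \cite{Ca}, and we are not aware of any computation of their fusion. Conformal blocks and a modular functor have been obtained from probabilistic Liouville theory \cite{GKRV,BGKRX}; our method is independent of that work.

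\begin{MThm}
Let $0<b^2<\frac12$, that is, $c>28$. There is a fully faithful unitary braided tensor functor from $\cP_b$ to the category of representations of the Virasoro net of central charge $c$. It respects direct integrals and sends $P_\l$ to $V_\l$. Thus $\cP_b$ is equivalent to the full subcategory of direct integrals of the $V_\l$. In particular
\begin{equation}
V_\l\boxtimes V_\mu\;\cong\;\int_0^{\infty\,\oplus} V_\nu\,d\nu ,
\end{equation}
the associativity isomorphism is given by the $6j$-symbols of Ponsot and Teschner, and the braiding by the $R$-operator of the modular double.
\end{MThm}

The proof rests on two analytic results. The first is that the screening charge $\int_I{:}e^{\phi(x)}{:}\,dx$ of a chiral free field exists as a positive self-adjoint operator, and that charges of disjoint intervals $q^2$-commute in the integrated sense. The second is that the bounded local observables commuting with the charge form exactly the local von Neumann algebra of the Virasoro net. As a by-product, the dual of the Virasoro net on the line is the net of the free current.

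Several ideas come from earlier work. Treating screening charges as positive operators, and deriving braid relations from their quantum dilogarithms, is due to Teschner \cite{Te1,Te2}, who worked at a physical level of rigor and built on Gervais and Neveu \cite{GN}. Sums of $q^2$-commuting exponentials are the screening operators of the lattice Virasoro algebra \cite{FV,FF}. Our second result is an operator algebraic form of the description of the Virasoro algebra as the kernel of a screening operator \cite{FF}. Implementing sectors by unitary matrices of charged fields goes back to Doplicher, Haag and Roberts, and we use the form given in \cite{SV}.

We do not treat $25<c\leq28$ or higher rank. Our analytic estimates use the local integrability of $|x-y|^{-2b^2}$.

The paper is arranged as follows. Section \ref{sec:prelim} describes the two categories. Section \ref{sec:screen} constructs the screening charges and computes their commutant. Section \ref{sec:main} builds the functor and proves the Main Theorem. Section \ref{sec:future} lists some remaining questions.

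\section{Positive representations and the Virasoro net}\label{sec:prelim}

Throughout, $0<b^2<\frac12$ and Hilbert spaces are separable.

\subsection{The quantum dilogarithm}

A \emph{positive} operator is self-adjoint, nonnegative and injective. For two such operators we write $A\prec B$ if $A^{is}BA^{-is}=e^{-2\pi b^2s}B$ for all $s\in\R$. This is the integrated form of $AB=q^2BA$. When $\log A$ and $\log B$ commute or form a Heisenberg pair, the monomials $AB$ and $A/B$ denote the positive operators $\exp(\log A\pm\log B)$.

The quantum dilogarithm
\begin{equation}
g(x)=\exp\Big(\frac14\int_{\R+i0}\frac{x^{-is}\,ds}{s\sinh(\pi s)\sinh(\pi b^2s)}\Big)
\end{equation}
has modulus one for $x>0$ and satisfies $g(q^{-1}x)=(1+x)g(qx)$. Shifting the contour gives, with $\kappa=(2\sin\pi b^2)^{-1}$,
\begin{equation}\label{taylor}
|g(x)-1|\leq Cx,\qquad |g(x)-1-i\kappa x|\leq Cx^2\qquad(x>0).
\end{equation}
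Hence the functions $g(tx)$, $t>0$, separate the points of $[0,\infty)$. A bounded operator that intertwines $g(tA)$ and $g(tB)$ for all $t$ therefore intertwines $A$ and $B$.

\begin{Lem}[\cite{Wo,BT}]
If $A\prec B$, then $A+B$ is self-adjoint on $D(A)\cap D(B)$, and
\begin{gather}
g(A+B)=g(A)g(B),\label{exp}\\
A+B=g(B/A)\,A\,g(B/A)^*=g(A/B)^*\,B\,g(A/B).\label{conj}
\end{gather}
\end{Lem}

The function $g$ is bounded for $0\leq\arg x\leq2\pi b^2$. So we may continue $A^{is}g(B)=g(e^{-2\pi b^2s}B)A^{is}$ to $s=-i$. This and its mirror image give
\begin{equation}\label{pass}
A\,g(B)\xi=g(B)(1+qB)^{-1}A\xi,\qquad B\,g(A)^*\xi=g(A)^*(1+q^{-1}A)^{-1}B\xi
\end{equation}
for $\xi\in D(A)$ and $\xi\in D(B)$ respectively. Both resolvents are contractions.

\subsection{Positive representations}

Let $e_1\prec e_2$ act irreducibly on $L^2(\R)$. For $\l\in\R$ the representation $P_\l$ is given by
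\begin{equation}\label{Plambda}
e=e_1+e_2,\quad f=f_1+f_2,\quad K=e^{-2\pi b\l}e_1/e_2,\qquad
f_1=e^{2\pi b\l}e_1^{-1},\quad f_2=e^{-2\pi b\l}e_2^{-1}.
\end{equation}
Here $e,f$ are the Chevalley generators multiplied by $2\sin\pi b^2$, as in \cite{FI}. We have
\begin{equation}
e_1\prec e_2\prec f_1\prec f_2\prec e_1,\qquad f_i\prec K\prec e_i,\qquad e_1f_2=K,\qquad e_2f_1=K^{-1}.
\end{equation}
By \eqref{conj}, $K$ and $e$ generate $B(L^2(\R))$, so $P_\l$ is irreducible.

An object of $\cP_b$ is a Hilbert space $P$ with operators $e,f,K$ unitarily equivalent to \eqref{Plambda} on some $L^2(\R)\ox M$, where now $\l$ is a self-adjoint operator on $M$. Morphisms are bounded operators intertwining $e^{is},f^{is},K^{is}$. Tensor products are formed with
\begin{equation}
\Delta e=e\ox K+1\ox e,\qquad \Delta f=f\ox1+K^{-1}\ox f,\qquad \Delta K=K\ox K .
\end{equation}

\begin{Thm}[\cite{PT2}; see also \cite{NT,SS}]\label{PT}
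We have $P_\l\cong P_{-\l}$ and $P_\l\ox P_\mu\cong\int_0^{\infty\,\oplus}P_\nu\,d\nu$.
\end{Thm}

So $\cP_b$ is a tensor category without unit. Its braiding is the flip composed with the $R$-operator \cite{Fa,BT}
\begin{equation}\label{R}
\mathcal R=\exp\Big(\frac{\log K\ox\log K}{2\pi ib^2}\Big)\,g(e\ox f).
\end{equation}

\begin{Lem}\label{dress}
On every object of $\cP_b$ we have $g(tf)^*(e+tK^{-1})g(tf)=tK+e$ for $t>0$.
\end{Lem}
\begin{proof}
We have $g(tf)=g(tf_1)g(tf_2)$. By \eqref{conj}, conjugation by the first factor takes $e_2+tK^{-1}$ to $e_2$ and fixes $e_1$. Conjugation by the second takes $e_1$ to $tK+e_1$ and fixes $e_2$.
\end{proof}

\subsection{The current and the Virasoro net}\label{sec:net}

Let $j(x)$, $x\in\R$, be the free current on its Fock space $\cH$. The vacuum vector is $\Omega$, the vacuum state is $\omega$, and $\omega(j(x)j(y))=-2b^2(x-y-i0)^{-2}$. For an open interval $I$, let $\cA(I)$ be the von Neumann algebra generated by $W(h)=e^{ij(h)}$ with real $h\in C_c^\infty(I)$. The vectors $W(h)\Omega$ are called \emph{coherent}. We use the following standard facts \cite{BMT,BS,Ca}.

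\begin{enumerate}
\item[(a)] The $W(h)$ act irreducibly. If $I$ is bounded or a half-line, then $\Omega$ is cyclic and separating for $\cA(I)$, and $\cA(I)$ is the commutant of the $W(h)$ with $h$ supported off $\bar I$. The modular group of $(\cA(\R_+),\omega)$ acts by dilations.

\item[(b)] The stress tensor $\frac1{4b^2}({:}j^2{:}-2(1+b^2)j')$ has central charge $c$. It generates a continuous projective unitary representation $U$ of the compactly supported diffeomorphisms of $\R$, with
\begin{equation}\label{law}
U(\gamma)j(x)U(\gamma)^*=\gamma'(x)j(\gamma x)+(1+b^2)\gamma''(x)/\gamma'(x).
\end{equation}
We write $\gamma X=U(\gamma)XU(\gamma)^*$. For $X\in\cA(I)$ this depends only on $\gamma$ near $\bar I$.

\item[(c)] Let $\cV(I)\subset\cA(I)$ be generated by the $U(\gamma)$ with $\gamma$ supported in $I$. On the cyclic subspace $\cH_{\cV}$ of $\Omega$, these algebras are the local algebras of the Virasoro net on $S^1=\R\cup\{\infty\}$. That net satisfies Haag duality, additivity, outer continuity and the Reeh--Schlieder property.

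\item[(d)] Apply \eqref{law} to the change of coordinate $x=\tan(\theta/2)$. For bounded $I$ this identifies $\cA(I)$ with the local algebra $\hat\cA(I)$ of the current $\hat j(\theta)$ on the circle. The net $\hat\cA$ is strongly additive and contains $\cV$. Each irreducible representation of $\hat\cA$ has positive energy \cite{We}, and so is a Fock module, determined by the value of $\hat j(1)$. For $\hat j(1)=\pm4\pi b\l$ its restriction to $\cV$ is $V_\l$.
\end{enumerate}

A representation of a net is a compatible family of normal representations of its local algebras. Write $I^c$ for the interval of $S^1$ complementary to $I$. A representation of $\cV$ on $\cH_\cV\ox P$ is \emph{localized in $I$} if each $X\in\cV(I^c)$ acts as $X\ox1$. By Haag duality it is then given by homomorphisms $\rho:\cV(J)\to\cV(J)\ox B(P)$ for $J\supset I$, and intertwiners lie in $\cV(I)\ox B(P_1,P_2)$. The tensor product is
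\begin{equation}
\rho'\boxtimes\rho=(\rho\ox\mathrm{id})\circ\rho',\qquad T'\boxtimes T=T\,(\rho_1\ox\mathrm{id})(T')\quad\text{for }T:\rho_1\to\rho_2 .
\end{equation}
The braiding is the natural isomorphism that equals the flip of $P'\ox P$ when $\rho$ is localized to the left of $\rho'$. The local algebras are of type III, so the spaces $P$ can be absorbed, and this is the usual category of \cite{FRS}.

We also need the potential $\phi$ of $j$. Given a bounded region, fix a test function $u_0$ of integral one supported to its left. For $u$ supported in the region, put $\phi(u)=j(h)$ where $-h'=u-(\int u)u_0$. Then $\phi'=j$, and in the region
\begin{equation}\label{cov}
\omega(\phi(x)\phi(y))=-2b^2\log\big(i(x-y)+0\big)+n(x)+n(y)+\mathrm{const},
\end{equation}
where $n(x)=2b^2\int u_0(y)\log|x-y|\,dy$ is smooth.

Let $\cF(I)$ be generated by the $e^{i\phi(u)}$ with $u\in C_c^\infty(I)$. A Weyl operator $W(h)$ shifts $\phi(x)$ by a multiple of $h(x)-\int hu_0$. So there are automorphisms $\chi_t:\phi\mapsto\phi+t$ of $\cF(I)$, and by (a) their fixed point algebra is $\cA(I)$. Thus $\cF(I)$ is a crossed product of $\cA(I)$ by $\R$, with dual action $\chi$. In particular the $\chi$-invariant operators constructed below do not depend on $u_0$.

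Say that $X$ has \emph{charge} $s$ if $\chi_t(X)=e^{ist}X$. Write $I<J$ if $\sup I\leq\inf J$. From \eqref{cov} we get \emph{twisted locality}: if $I<J$ and $X$ is a unitary of charge $s$, then
\begin{equation}\label{twist}
\Ad X=\chi_{2\pi b^2s}\ \text{ on }\cF(I)\ \text{ if }X\in\cF(J),\qquad
\Ad X=\chi_{-2\pi b^2s}\ \text{ on }\cF(J)\ \text{ if }X\in\cF(I).
\end{equation}

\section{Screening charges}\label{sec:screen}

\subsection{Construction}

A \emph{grid} on a bounded interval $I$ consists of a partition into consecutive cells $I_k$, weights $w_k>0$, and functions $u_k\in C_c^\infty(I_k)$ with $\int u_k=1$ and $0\leq u_k\leq M/|I_k|$. It defines the positive operators
\begin{equation}
v_k=w_k\exp\Big(\phi(u_k)+b^2\iint u_k(x)u_k(y)\log|x-y|\,dx\,dy\Big),\qquad v_k\prec v_l\quad(k<l).
\end{equation}
A sequence of grids is \emph{admissible} if $M$ is fixed, the mesh tends to zero, and $w_k/|I_k|\to1$ uniformly.

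\begin{Thm}\label{screen}
Along every admissible sequence, $\sum v_k$ converges in the strong resolvent sense to the same positive operator $S_I$. It is affiliated with $\cF(I)$ and has the following properties.
\begin{itemize}
\item[(i)] $\chi_t(S_I)=e^tS_I$. If $I<J$ then $S_I\prec S_J$. If they are also adjacent, the charge of their union is $S_I+S_J$.
\item[(ii)] $U(\gamma)S_IU(\gamma)^*=S_{\gamma I}$ for $\gamma$ supported to the right of $u_0$.
\item[(iii)] If $\xi$ is coherent, then $S_I\xi=\lim\sum v_k\xi$. Moreover $\|S_I\xi\|\leq C|I|^{1-b^2}$, uniformly for $I$ in a bounded region.
\end{itemize}
\end{Thm}

\begin{proof}
\emph{Step 1.} Let $\xi$ be coherent, and take cells of two grids. By \eqref{cov}, $\<v_k\xi,v'_l\xi\>$ equals
\[
w_kw'_l\exp\Big(-2b^2\iint u_k(x)u_l'(y)\log(i(x-y)+0)\Big)
\]
times exponentials of averages of fixed smooth functions. By Jensen's inequality its modulus is at most $C\int_{I_k}\int_{I'_l}|x-y|^{-2b^2}$. Since $2b^2<1$, sums over pairs of cells converge to double integrals that do not depend on the grids. For an interval $L\subset I$, let $B_L$ be the sum of the $v_k$ with $I_k\subset L$. We conclude that $B_L\xi$ has a limit independent of the sequence, and
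\begin{equation}\label{block}
\|B_L\xi\|^2\leq C|L|^{2-2b^2}.
\end{equation}

\emph{Step 2.} Fix $t>0$. We show that $g(tB_I)\xi$ converges. Divide $I$ into $N$ equal blocks. By \eqref{exp}, \eqref{taylor} and \eqref{pass}, deleting one term $v_k$ from $B_I$ changes $g(tB_I)\xi$ by at most $C\|v_k\xi\|$, which tends to zero with the mesh. So we may delete the cells that contain an endpoint of a block.

Let $B_1,\dots,B_N$ and $B_1',\dots,B'_N$ be the block sums of two grids. Put
\[
\eta_m=g\big(t(B_{m+1}+\dots+B_N)\big)\xi,\qquad\text{so that}\quad \eta_{m-1}=g(tB_m)\eta_m,\quad\eta_N=\xi,
\]
and define $\eta_m'$ likewise. Each of $B_m,B_m'$ precedes, for $\prec$, the later blocks of both grids. Hence \eqref{pass} gives
\[
\|B\eta\|\leq\|B\xi\|,\qquad\|(B_m-B'_m)\eta_m\|\leq\|(B_m-B_m')\xi\|
\]
for all $B\in\{B_m,B'_m\}$ and $\eta\in\{\eta_m,\eta'_m\}$. Now write
\begin{align*}
\<\eta'_{m-1},\eta_{m-1}\>-\<\eta'_m,\eta_m\>={}&\<\eta_m',(g(tB_m)-1)\eta_m\>+\<(g(tB'_m)-1)\eta'_m,\eta_m\>\\
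&+\<(g(tB'_m)-1)\eta'_m,(g(tB_m)-1)\eta_m\>
\end{align*}
and expand by \eqref{taylor}. The linear terms add up to $i\kappa t\<\eta'_m,(B_m-B'_m)\eta_m\>$. The other terms are at most $C(\|B_m\xi\|^2+\|B'_m\xi\|^2)$. Summing over $m$, we obtain
\begin{equation}
\|\eta_0-\eta_0'\|^2\leq C\sum_{m=1}^N\Big(\|(B_m-B_m')\xi\|+\|B_m\xi\|^2+\|B'_m\xi\|^2\Big).
\end{equation}
By Step 1, the upper limit of the right side as both meshes tend to zero is at most $CN^{2b^2-1}$. Since $N$ is arbitrary, $g(tB_I)$ converges strongly, and the limit does not depend on the sequence. The mirror argument, using the second formula in \eqref{pass}, shows that $g(tB_I)^*$ converges strongly too.

\emph{Step 3.} The $*$-algebra generated by the functions $g(tx)$ is dense in $C[0,R]$ for every $R$. By \eqref{block}, the spectral measures of $B_I$ in each coherent vector are tight. Hence $F(B_I)$ converges strongly for all bounded continuous $F$ on $[0,\infty)$, and $B_I$ converges to a self-adjoint operator $S_I\geq0$. Step 1 then gives (iii), and shows that $S_I\ne0$.

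Conjugation by $W(h)$ multiplies the $v_k$ by numbers in a fixed interval $[C^{-1},C]$. By operator monotonicity,
\[
(1+CtS_I)^{-1}\leq W(h)(1+tS_I)^{-1}W(h)^*\leq(1+C^{-1}tS_I)^{-1}.
\]
Letting $t\to\infty$, we see that the projection onto $\ker S_I$ commutes with every $W(h)$. It is therefore zero, and $B_I^{is}\to S_I^{is}$ strongly.

Homogeneity passes to the limit, and gives $S_I\prec S_J$ by \eqref{twist}. Additivity passes to the limit by \eqref{exp}. Finally, $U(\gamma)v_kU(\gamma)^*$ is the operator attached to the cell $\gamma I_k$, the function $\gamma_*u_k$ and the weight $w_k\gamma'(x)^{1+b^2}\gamma'(x)^{-b^2}(1+o(1))$, where $x\in I_k$. These data form an admissible sequence on $\gamma I$, which proves (ii).
\end{proof}

\begin{Rem}
Since $(\sum v_k)^{1/b^2}=\sum v_k^{1/b^2}$ by \cite{BT}, the operator $S_I^{1/b^2}$ is the limit of sums approximating the dual screening charge. This is the free field form of the transcendental relations of \cite{FI}.
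\end{Rem}

\subsection{The commutant of the screening charge}

\begin{Thm}\label{commutant}
For every bounded interval $I$, we have $\cV(I)=\cA(I)\cap\{S_I^{is}\}_{s\in\R}'$.
\end{Thm}

\begin{proof}
Denote the right side by $\cW(I)$. By Theorem \ref{screen}, it contains $\cV(I)$, increases with $I$, and satisfies $\gamma\cW(I)=\cW(\gamma I)$.

\emph{Step 1: a Ward identity.} Let $\bar I\subset J$. For $X\in\cA(I)$ and a real smooth function $p$, let $F_X(p)$ be the vacuum expectation of the image of $X$ under $j\mapsto j+p'$. This is the expectation of $X$ in a coherent vector. So $F_X$ extends to an entire function of complex $p\in C^3(\bar J)$, and $X\mapsto F_X(p)$ is a normal functional. On Weyl operators, $F_{W(h)}(p)=\omega(W(h))\exp(i\int hp')$.

Given a real polynomial $p$, choose a coherent vector $\xi$ such that $\<\xi,\phi(x)\xi\>+n(x)-p(x)$ is constant on $J$. Put
\[
G(z)=e^{p(z)}F_X\big(p-2b^2\log(z-\,\cdot\,)\big).
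\]
For $X=W(h)$, formula \eqref{cov} and Theorem \ref{screen}(iii) give
\[
\<S_J\xi,X\xi\>=C\int_JG(x-i0)\,dx,\qquad\<\xi,XS_J\xi\>=C\int_JG(x+i0)\,dx ,
\]
with $C>0$ independent of $X$. The difference is $C\oint G(z)\,dz$ over a large circle. Both this integral and the difference of matrix elements are normal in $X$, so they agree for all $X\in\cA(I)$. Thus $\oint G=0$ when $X\in\cW(I)$.

Write $p=\sum_{m\geq1}t_mx^m$ and $\partial_m=\partial/\partial t_m$, and regard $F_X$ as a power series in the $t_m$, with $\deg t_m=m$. Expanding at $z=\infty$, we find that for $X\in\cW(I)$ every homogeneous component of $F_X$ is annihilated by
\begin{equation}
\Sigma=\operatorname{Res}_z\ \exp\Big(\sum_m t_mz^m\Big)\exp\Big(2b^2\sum_m\frac{z^{-m}}m\partial_m\Big).
\end{equation}

\emph{Step 2: the Virasoro action.} Let $m\geq1$, and let $\gamma_s$ be a flow generated by $x^{m+1}\partial_x$ near $\bar I$. We claim that, coefficient by coefficient,
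\begin{equation}\label{Lm}
\frac d{ds}F_{\gamma_sX}\Big|_{s=0}=L_mF_X,\qquad L_m=\sum_{k\geq1}kt_k\partial_{k+m}+(m+1)(1+b^2)\partial_m-b^2\sum_{k=1}^{m-1}\partial_k\partial_{m-k}.
\end{equation}
For $X=W(h)$ this follows by differentiating
\[
F_{\gamma X}(p)=\exp\Big(b^2\iint h'(x)h'(y)\log|\gamma x-\gamma y|+i\int h\,\big(p\circ\gamma+(1+b^2)\log\gamma'\big)'\Big).
\]
The coefficients of $F_X$ are matrix elements of $X$ between finite particle vectors in the domain of the stress tensor. So both sides of \eqref{Lm} are normal in $X$, and the claim follows.

The $L_m$ are the positive modes of the Virasoro algebra on the Fock module $\C[t_1,t_2,\dots]$ of weight $0$. The map $\Sigma$ is the screening homomorphism to the Fock module of weight $1$ \cite{FF}. For $c>1$, the Kac determinant formula \cite{KR} shows that the Verma module of weight $1$ is irreducible, and that the irreducible module of weight $0$ has character $\prod_{m\geq2}(1-x^m)^{-1}$. So the target of $\Sigma$ is irreducible. As $\Sigma t_1\neq0$, the map is onto. Comparing characters, we see that $\ker\Sigma$ is the irreducible module of weight $0$.

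\emph{Step 3: a conditional expectation.} The kernel of $\Sigma$ is zero in degree one. Hence $(L_1F_X)(0)=0$ for every bounded $L$ and $X\in\cW(L)$. By \eqref{Lm}, $\omega(\mu_sX)$ is constant along the flow $\mu_s(x)=x/(1-sx)$, as long as the pole stays outside $\bar L$.

We may assume $I=(0,1)$. Let $\cW_0$ be generated by the $\cW(L)$ with $\bar L\subset I$. The map $\mu_1$ sends $I$ to $\R_+$, and carries the dilations of $\R_+$ back to a flow $\Lambda_s$ on $I$. This flow extends to a compactly supported flow on $\R$. For $X,Y\in\cW(L)$ we have
\[
\omega(X\,\Lambda_sY)=\omega\big((\mu_1X)\,e^s(\mu_1Y)\big),
\]
where $e^s$ acts by dilation. By (a) this function satisfies the KMS condition. So $\Lambda_s$, suitably parametrized, is the modular group of $(\cW_0,\omega)$. It preserves $\cV(I)$. By Takesaki's theorem \cite{Ta}, there is an $\omega$-preserving conditional expectation $E:\cW_0\to\cV(I)$.

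\emph{Step 4: $E$ is injective.} Let $E(X)=0$. Then $\omega(A^*XB)=0$ for $A,B\in\cV(I)$. By the Reeh--Schlieder property, all matrix elements of $X$ in $\cH_\cV$ vanish. In particular $\omega(\gamma X)=0$ for every $\gamma$.

Consider the span of the series $F_{\gamma X}$, closed for coefficientwise convergence. Its elements have zero constant term, and by \eqref{Lm} it is stable under the $L_m$. So no product of the $L_m$ takes a homogeneous component of $F_X$ to a nonzero constant. These components lie in the irreducible module $\ker\Sigma$, and hence vanish. Thus $F_X$ vanishes on polynomials, and by density on all smooth functions. Every coherent expectation of $X$ is then zero, so $X=0$.

We have shown that $\cW_0=\cV(I)$. Applied to larger intervals, this gives $\cW(I)\subset\cV(J)$ whenever $\bar I\subset J$. Outer continuity completes the proof.
\end{proof}

\subsection{Moving the point at infinity}

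The current is adapted to the point $\infty$. The screening charges allow us to replace this point by another. For a bounded interval $L$ and $z\in\R\setminus\bar L$, define on $\cA(L)$
\begin{equation}
D_z=\Ad g\big(S_L/S_{(z,\inf L)}\big)\quad\text{if }z<L,\qquad
D_z=\Ad g\big(S_L/S_{(\sup L,z)}\big)^*\quad\text{if }z>L .
\end{equation}

\begin{Prop}\label{move}
\begin{itemize}
\item[(i)] The image of $D_z$ lies in $\cV(J)$, where $J$ is the interval spanned by $L$ and $z$. As $z\to\pm\infty$, $D_z(X)\to X$ strongly. Consequently $\cV$ and $\cA$ agree on half-lines, and $\cH_\cV=\cH$.
\item[(ii)] Let $r$ be the rotation of $S^1$ with $r(\infty)=z$, and let $U(r)$ implement it in the vacuum representation of $\cV$ on $\cH$. For $X\in\hat\cA(L)$ we have $U(r)\,(r^{-1}X)\,U(r)^*=D_z(X)$.
\end{itemize}
\end{Prop}

\begin{proof}
We treat $z<L$; the other case is symmetric.

(i) The operator $X$ commutes with $S_{(z,\inf L)}$. By \eqref{conj}, $D_z(X)$ commutes with $S_{(z,\inf L)}+S_L=S_J$. It is also $\chi$-invariant, so Theorem \ref{commutant} applies.

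For the limit take $L=(0,1)$, and put $\epsilon=1/|z|$. By dilation invariance,
\[
\|(g(S_L/S_{(z,0)})-1)\Omega\|=\|(g(S_{(0,\epsilon)}/S_{(-1,0)})-1)\Omega\| .
\]
The last ratio is conjugate to $S_{(0,\epsilon)}$ by a Gaussian in $\log S_{(-1,0)}$ that does not depend on $\epsilon$. By Theorem \ref{screen}(iii), $S_{(0,\epsilon)}\to0$ in the strong resolvent sense. So the norm tends to zero. As $\Omega$ is separating for $\cA((-\infty,1))$, we get $g(S_L/S_{(z,0)})\to1$ strongly.

(ii) The interval $L_0=r^{-1}L$ is bounded. Let $X_0=r^{-1}X$ and $y<L_0$. The rotation maps $[y,\sup L_0]$ to a bounded interval. On $\cV((y,\sup L_0))$ it therefore acts as a compactly supported diffeomorphism of $\R$. By (i) and Theorem \ref{screen}(ii),
\[
U(r)D_y(X_0)U(r)^*=D_{ry}(X).
\]
Let $y\to-\infty$, so that $ry\to z$. The left side tends to $U(r)X_0U(r)^*$. The right side tends to $D_z(X)$, by Theorem \ref{screen}(ii) and the continuity of $U$.
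\end{proof}

By (a) and part (i), $\cA(I)$ is the commutant of $\cV(\R\setminus\bar I)$. This is the statement about the dual net made in the introduction.

\section{Main theorem}\label{sec:main}

\subsection{Multiplets}

Let $P$ be an object of $\cP_b$, and put $k_t=K^{it/2\pi b^2}$. Then $k_tfk_t^*=e^tf$. Operators on $\cH$ and on $P$ are regarded as operators on $\cH\ox P$.

\begin{Def}
A \emph{multiplet} for $P$ on a bounded interval $I$ is a unitary $\psi\in\cF(I)\ox B(P)$ such that
\begin{equation}\label{mult}
\chi_t(\psi)=\psi\,k_t^*,\qquad\psi^*S_I\psi=S_IK+e .
\end{equation}
\end{Def}

For $J\supset I$, let $J_-$ and $J_+$ be the parts of $J$ to the left and right of $I$. Let $S_\pm$ be their charges, with $S_\pm=0$ for an empty part. If $u_\pm$ is supported in $J_\pm$ and has integral one, the first condition in \eqref{mult} and twisted locality give
\begin{equation}\label{shift}
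\psi^*\phi(u_\pm)\psi=\phi(u_\pm)\mp\log K,\qquad\psi^*S_\pm\psi=S_\pm K^{\mp1}.
\end{equation}

\begin{Lem}\label{ex}
Every object has a multiplet on every interval.
\end{Lem}
\begin{proof}
Split $I$ at a point $z$ into two intervals with charges $S_1\prec S_2$, and put $Y=S_2/S_1$. We first construct a unitary $\vartheta\in\cF(I)\ox B(P)$ with
\begin{equation}\label{theta}
\chi_t(\vartheta)=\vartheta\,k_t^*,\qquad\vartheta^*S_1\vartheta=e_1,\qquad\vartheta^*S_2\vartheta=e_2 .
\end{equation}
By the Stone--von Neumann theorem, $S_1,S_2$ generate a type I factor, which we identify with $B(L^2(\R))$ by $S_i\mapsto e_i$. Let $\Xi$ be the flip of these two factors. On the first of them $\chi_t=\Ad Y^{it/2\pi b^2}$. Since $e_2/e_1=e^{-2\pi b\l}K^{-1}$, we get
\[
\chi_t(\Xi)=\Xi\,k_t^*\,(e^{2\pi b\l}Y)^{-it/2\pi b^2}.
\]
Split the second interval again, into parts with charges $S_2'\prec S_2''$, and put $Z=S_1S_2''/S_2'$. Then $Z$ commutes with $S_1$ and $S_2$, and $\chi_t(Z)=e^tZ$. So
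\[
\vartheta=\Xi\,\exp\Big(\frac i{2\pi b^2}\log Z\,\log(e^{2\pi b\l}Y)\Big)
\]
satisfies \eqref{theta}. Now put $\psi=\vartheta\,g(S_If_2)$. The first condition in \eqref{mult} holds. By \eqref{conj}, conjugation by $g(S_If_2)$ takes $e_1$ to $S_IK+e_1$ and fixes $e_2$, which gives the second.
\end{proof}

\begin{Lem}\label{ext}
Let $\psi$ and $\psi'$ be multiplets on $I$ for $P$ and $P'$.
\begin{itemize}
\item[(i)] For $J\supset I$, the unitary $\psi_J=\psi\,g(S_+f)$ is a multiplet on $J$. If $L\supset J$, then $(\psi_J)_L=\psi_L$.
\item[(ii)] The product $\psi\psi'$ is a multiplet for $P'\ox P$, and $(\psi\psi')_J=\psi_J\psi'_J$.
\end{itemize}
\end{Lem}
\begin{proof}
(i) The first condition in \eqref{mult} follows from $k_tfk_t^*=e^tf$. By \eqref{shift},
\[
\psi^*S_J\psi=(S_-+S_I)K+(e+S_+K^{-1}).
\]
The operator $S_+f$ commutes with the first summand. By Lemma \ref{dress}, conjugation by $g(S_+f)$ turns the second into $S_+K+e$. The total is $S_JK+e$. Transitivity follows from \eqref{exp}.

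(ii) The first condition is clear, and $\psi'^*(S_IK+e)\psi'=S_IK'K+(e'K+e)$. By \eqref{shift} and \eqref{exp},
\[
\psi_J\psi'_J=\psi\psi'\,g(S_+K'^{-1}f)\,g(S_+f')=\psi\psi'\,g\big(S_+(K'^{-1}f+f')\big).\qedhere
\]
\end{proof}

\subsection{The tensor functor}

For a multiplet $\psi$ on $I$, a bounded $J\supset I$ and $X\in\cV(J)$, put
\begin{equation}\label{rho}
\rho_\psi(X)=\psi_J\,(X\ox1)\,\psi_J^* .
\end{equation}

\begin{Prop}
Formula \eqref{rho} defines a representation of the Virasoro net on $S^1$, localized in $I$.
\end{Prop}
\begin{proof}
The operator $X$ commutes with $k_t$ and with $S_JK+e$. So $\rho_\psi(X)$ is $\chi$-invariant and commutes with $S_J$. By Theorem \ref{commutant} it lies in $\cV(J)\ox B(P)$. Enlarging $J$ multiplies $\psi_J$ on the right by a unitary that commutes with $X$, so $\rho_\psi$ does not depend on $J$. If $X\in\cV(J_\pm)$, then $X$ commutes with $\psi$ and $S_+$, so $\rho_\psi(X)=X\ox1$.

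Let $\psi^1$ be a multiplet for $P$ on another interval $I_1$. The unitary $w=\psi^1_J\psi_J^*$ does not depend on $J\supset I\cup I_1$. By \eqref{mult} and Theorem \ref{commutant} it lies in $\cV(J)\ox B(P)$, and $\rho_{\psi^1}=\Ad w\circ\rho_\psi$.

Given any interval $L\subset S^1$, choose $I_1$ disjoint from $L$, and let $X\in\cV(L)$ act as $w^*(X\ox1)w$. This agrees with $\rho_\psi$ on bounded subintervals of $L$. It agrees with $X\ox1$ on small subintervals containing $\infty$. By additivity these prescriptions are compatible. For $L=I^c$ we may take $w=1$.
\end{proof}

Fix $I$, and consider pairs $(P,\psi)$ with the morphisms of $\cP_b$ and the product
\[
(P',\psi')\ox(P,\psi)=(P'\ox P,\psi\psi').
\]
By Lemmas \ref{ex} and \ref{ext}, forgetting $\psi$ is a tensor equivalence onto $\cP_b$.

\begin{Thm}\label{functor}
The assignments $(P,\psi)\mapsto\rho_\psi$ and $\tau\mapsto\psi_2\tau\psi_1^*$, for $\tau:P_1\to P_2$, define a fully faithful unitary braided tensor functor.
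\end{Thm}

\begin{proof}
\emph{Tensor structure.} By \eqref{mult} and Theorem \ref{commutant}, $\psi_2\tau\psi_1^*$ lies in $\cV(I)\ox B(P_1,P_2)$. Since $\tau$ intertwines $f$, it equals $\psi_{2,J}\tau\psi_{1,J}^*$ for every $J$. So it is an intertwiner. We thus have a faithful $*$-functor. Lemma \ref{ext}(ii) gives $\rho_{\psi\psi'}=\rho_{\psi'}\boxtimes\rho_\psi$. For morphisms,
\[
(\psi_2\tau\psi_1^*)\;\psi_1(\psi_2'\tau'\psi_1'^*)\psi_1^*=\psi_2\psi_2'\,(\tau'\ox\tau)\,(\psi_1\psi_1')^* .
\]
So the functor preserves tensor products strictly.

\emph{Fullness.} Let $T\in\cV(I)\ox B(P_1,P_2)$ be an intertwiner, and put $\tau_J=\psi_{2,J}^*T\psi_{1,J}$. It lies in $\cF(J)\ox B(P_1,P_2)$ and commutes with $\cV(J)$. It does not change when $J$ is enlarged to the left. Let $y=\sup J$. Diffeomorphisms supported in such an enlargement fix $\tau_J$, and they can move $J$ to $(y-\epsilon,y)$ for any small $\epsilon$. So the matrix entries of $\tau_J$ lie in $\bigcap_\epsilon\cF((y-\epsilon,y))$.

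This intersection commutes with $W(h)$ whenever $h$ equals $\int hu_0$ near $y$. Such $h$ are dense in the one-particle space, because a point has zero $H^{1/2}$-capacity. The intersection is therefore $\C$, and $\tau_J\in1\ox B(P_1,P_2)$.

Put $\tau=\tau_I$. Since $T$ is $\chi$-invariant, $\tau$ intertwines $K$. Since $T$ commutes with $S_I$, $\tau$ intertwines $g(t(S_IK+e))=g(tS_IK)g(te)$, and hence $e$. Finally, $\tau_J=g(S_+f)^*\tau\,g(S_+f)$ acts trivially on $\cH$, and the spectrum of $S_+\neq0$ is $[0,\infty)$. So $g(tf)^*\tau\,g(tf)$ does not depend on $t$. Letting $t\to0$ shows that $\tau$ intertwines $f$. Thus $\tau$ is a morphism and $T=\psi_2\tau\psi_1^*$.

\emph{Braiding.} By naturality it suffices to treat one pair of multiplets for $P$ and $P'$. Split $I$ into $I_1<I_2$, and take $\psi$ on $I_1$ and $\psi'$ on $I_2$. Then $\psi_I=\psi\,g(S_{I_2}f)$ and $\psi'_I=\psi'$. Put $N=\exp(\log K'\log K/2\pi ib^2)$.

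By \eqref{shift}, conjugation by $\psi'$ acts on $\cF(I_1)$ as $\chi_{\log K'}$. So $\psi'^*\psi\psi'=\psi N$. Also $N\,K'f\,N^*=f$. Therefore
\begin{align*}
\psi_I\psi'_I&=\psi\psi'\,g\big((S_{I_2}K'+e')f\big)=\psi'\psi\,N\,g(S_{I_2}K'f)\,g(e'f)\\
&=\psi'\psi\,g(S_{I_2}f)\,N\,g(e'f)=\psi'_I\psi_I\,\mathcal R,
\end{align*}
where $\mathcal R$ is the operator \eqref{R} on $P'\ox P$. So the functor sends the braiding of $\cP_b$ to the flip. This is the braiding of the net, because $\rho_{\psi_I}$ is localized to the left of $\rho_{\psi'_I}$.
\end{proof}

\subsection{Identification with the Verma modules}

\begin{Thm}\label{ident}
For $P=P_\l$, the representation $\rho_\psi$ is equivalent to $V_\l$.
\end{Thm}

\begin{proof}
We extend $\rho_\psi$ to the current on the circle and compute its total charge. Take $\psi$ as in Lemma \ref{ex}, with the point $z\in I$ and the operators $\vartheta,S_1,S_2,Y$ used there.

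\emph{Step 1: extension on the line.} For $\bar I\subset J$ put
\[
\Gamma_J=g(S_+/S_2)\,g(S_-/S_1)^* .
\]
The two factors commute and do not depend on $\l$. Formula \eqref{shift} holds for $\vartheta$, so \eqref{theta} gives
\begin{equation}\label{Gamma}
\Gamma_J\vartheta=\vartheta\,g(S_+f_1)\,g(S_-f_2)^* .
\end{equation}
The operator $S_+f_1$ commutes with $S_-f_2$ and with $S_If_2$. Using \eqref{exp}, we find
\[
\Gamma_J\vartheta\,g(S_Jf_2)=\vartheta\,g(S_If_2)\,g(S_+f_1)\,g(S_+f_2)=\psi_J .
\]
Define $\hat\rho=\Ad(\Gamma_J\vartheta)$ on $\cA(J)$. It agrees with $\rho_\psi$ on $\cV(J)$, because $\cV(J)$ commutes with $S_J$. By \eqref{Gamma}, enlarging $J$ multiplies $\Gamma_J\vartheta$ on the right by a unitary commuting with $\cA(J)$. So $\hat\rho$ is defined consistently on all bounded intervals. On $\cA(J_\pm)$ only one factor of $\Gamma_J\vartheta$ acts, and $\hat\rho=D_z$ there.

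\emph{Step 2: extension across infinity.} Let $r$ be the rotation with $r(\infty)=z$. The interval $r^{-1}I^c$ is bounded. For $X\in\hat\cA(I^c)$ put
\[
\hat\rho(X)=U(r)\,(r^{-1}X)\,U(r)^*\ox1 .
\]
This equals $X\ox1$ on $\cV(I^c)$. By Proposition \ref{move}(ii), it agrees with Step 1 on bounded subintervals of $I^c$. These subintervals generate, by strong additivity. Hence the algebras of disjoint subintervals of $J$ and of $I^c$ have commuting images.

Normal representations on a cover of the circle that agree on overlaps, and commute on disjoint intervals, define a representation of the net \cite[Lemma 1.9]{BDH}. So $\hat\rho$ is a representation of $\hat\cA$ extending $\rho_\psi$. By Theorem \ref{functor}, $\rho_\psi$ is irreducible, and so is $\hat\rho$. By (d), $\hat\rho$ is a Fock module.

\emph{Step 3: the charge.} Choose $h\in C_c^\infty(J)$ equal to $1$ near $\bar I$. Then $j(h)=\phi(u_+)-\phi(u_-)$, where $u_\pm$ has integral one and is supported in $J_\pm$. By \eqref{shift} and \eqref{theta},
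\[
\vartheta^*j(h)\vartheta=j(h)-2\log K,\qquad\vartheta^*(\log Y)\vartheta=-\log K-2\pi b\l .
\]
Hence $\vartheta\,j(h)\,\vartheta^*=j(h)-2\log Y-4\pi b\l$, and
\[
\hat\rho(j(h))=\Gamma_J\big(j(h)-2\log Y\big)\Gamma_J^*-4\pi b\l .
\]
The function $1-h$ is supported in $I^c$, where $\hat\rho$ does not depend on $\l$. So the scalar $\hat\rho(\hat j(1))$ equals $4\pi b(\l_0-\l)$, with $\l_0$ independent of $\l$. By (d), $\rho_\psi\cong V_{\l-\l_0}$. Since $P_\l\cong P_{-\l}$, we have $(\l-\l_0)^2=(\l+\l_0)^2$ for all $\l$. Thus $\l_0=0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Theorem \ref{functor} provides the functor. The multiplet of Lemma \ref{ex} decomposes over the spectrum of $\l$, so the functor respects direct integrals. By Theorem \ref{ident}, its essential image consists of the direct integrals of the $V_\l$. The fusion rule is the image of Theorem \ref{PT}. The $6j$-symbols of \cite{PT2} are by definition the associativity isomorphism of $\cP_b$ written in these decompositions, and a tensor equivalence preserves it.
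\end{proof}

\section{Future perspectives}\label{sec:future}

We close with three questions that the proof leaves open.

(1) \emph{The range $25<c\leq28$.} Here $\frac12\leq b^2<1$, and the second moment estimate \eqref{block} fails. The same threshold ends the square integrable phase of Gaussian multiplicative chaos, where fractional moments allow one to continue. We expect the Main Theorem to hold for all $c>25$. A proof needs new versions of Theorem \ref{screen} and of the Ward identity in Theorem \ref{commutant}.

(2) \emph{Higher rank.} Theorem \ref{screen} applies to each simple root of a free field with values in a Cartan subalgebra. The proof of Theorem \ref{commutant} reduces an operator algebraic question to the kernel of the algebraic screening operators, which in general is the $W$-algebra \cite{FF}. To reach the full equivalence proposed in \cite{FI}, one has to construct multiplets in higher rank, with the universal $R$-operator in place of $g(S_+f)$.

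(3) \emph{Conformal blocks and smaller weights.} It remains to compare the associativity isomorphism found here with the change of basis for the conformal blocks of \cite{GKRV,BGKRX}. It is also natural to ask which representations of the modular double correspond to the unitary Virasoro modules of lowest weight below $Q^2/4$. An answer would describe the whole representation category of the Virasoro net.

\end{document}
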